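\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theor}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\cs}{\mathrm{cs}}
\newcommand{\kc}{k^\circ}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\gX}{\mathfrak X}
\newcommand{\gY}{\mathfrak Y}
\newcommand{\gU}{\mathfrak U}
\newcommand{\bR}{\mathbf R}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bA}{\mathbf A}

\begin{document}

\title[Polystable reduction of Berkovich spaces]{Polystable reduction of Berkovich spaces in residue characteristic zero}
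\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a complete real-valued field of residue characteristic zero. We show that every compact quasi-smooth strictly $k$-analytic space has a strictly polystable formal model over a finite extension of $k$. The space need not be algebraic and the valuation need not be discrete. The model is a subdivision of a log smooth model that is constructed canonically. Temkin's local uniformization conjecture over $k$ follows.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $k$ be a complete non-trivially real-valued field and let $X$ be a compact quasi-smooth strictly $k$-analytic space. Extending a result of Hartl \cite{Hartl}, Temkin proved in \cite{Tem17} that after a finite extension of $k$ there is a quasi-\'etale covering of $X$ by a space with a strictly semistable model. His introduction records two stronger expectations. The local one, called the local uniformization conjecture, is that the covering can be made of affinoid domains in $X$. The global one is that $X$ itself has a log smooth formal model.

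In residue characteristic zero the global statement is known in two situations. If $k$ is discretely valued, formal models are noetherian, and one combines the desingularization theorem of \cite{Tem08} with \cite{KKMS}. If $X$ is algebraic, it is defined over a finitely generated subring of $k$, and one uses toroidalization of morphisms \cite{AK,ATW}. Adiprasito, Liu, Pak and Temkin \cite{ALPT} then refine the log smooth model to a polystable one. Neither argument covers a general $X$: its models are not noetherian, and they are algebraizable only locally.

This paper settles both conjectures for all $k$ of residue characteristic zero.

\begin{theor}\label{main}
Assume that the residue field of $k$ has characteristic zero. Let $X$ be a compact quasi-smooth strictly $k$-analytic space with a formal model $\gX$. Then there is a finite extension $l/k$ with the following properties.

(i) The space $X\otimes_kl$ has a strictly polystable formal model that dominates $\gX\otimes_{\kc}l^\circ$.

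(ii) The space $X\otimes_kl$ is a finite union of affinoid domains $\mathcal M(\mathcal A_i)$ such that each $\Spf(\mathcal A_i^\circ)$ is strictly semistable over $l^\circ$.
\end{theor}

The main step is Theorem~\ref{formalth}. Over an algebraically closed $k$, it assigns to $\gX$ a log smooth modification that commutes with smooth morphisms, automorphisms and extensions of $k$.

\begin{rem}
(i) One cannot replace ``polystable'' by ``semistable'' in Theorem~\ref{main}(i). A product of two annuli with incommensurable moduli is a counterexample, see \cite[\S1.1]{Tem17}.

(ii) Part (ii) was announced without proof in \cite[\S1.4]{Tem17}. The principal new statement is the global part (i). With it, results that assume a polystable model apply to every $X$ as above, after a finite extension. Berkovich's deformation retraction onto a skeleton \cite{Ber} is one example.

(iii) We fall short of the full conjectures: neither is proved here in positive residue characteristic. The recent work on resolution in characteristic $p$ reported in \cite{PS} concerns varieties over a perfect field. We do not know how to deduce log smoothness over a valuation ring from it.
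\end{rem}

\subsection{The method}
Two deep theorems are used as black boxes. One is the relative desingularization of Abramovich, Temkin and W{\l}odarczyk \cite{ATW}, which is functorial and produces stacks. The other is the subdivision theorem of \cite{ALPT}.

Locally, $\gX$ is the completion of a scheme over $\kc$, and this scheme descends to a noetherian base. There we apply \cite{ATW}, pull the result back to $\kc$, and remove the stabilizers by one canonical blow-up. This blow-up is a variant of the torific blow-up of Abramovich and de Jong \cite{AdJ}, see also \cite{AKMW,AT}. We perform it over $\kc$, where the outcome does not depend on the noetherian base.

The local modifications must then be glued, although different algebraizations are related only by transcendental isomorphisms. Elkik's theorem approximates such an isomorphism by an \'etale correspondence, and a modification of formal schemes is insensitive to a sufficiently small perturbation. The idea of combining approximation with functoriality in this way comes from Temkin's work on noetherian formal schemes \cite{Tem08,Tem12}.

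\subsection{Structure of the paper}
Section~\ref{algsec} constructs the canonical modification of an affine $\kc$-scheme, see Theorem~\ref{algth}. Section~\ref{formalsec} extends it to formal schemes in Theorem~\ref{formalth} and deduces Theorem~\ref{main}.

\subsection{Future research}
The gluing argument does not use the characteristic. So any toroidal modification of affine schemes that commutes with smooth morphisms would give the formal statement in residue characteristic $p$ as well. The missing ingredient there is an analogue of Theorem~\ref{atw}.

\section{The algebraic case}\label{algsec}

\subsection{Conventions}
Until \S\ref{descsec}, the field $k$ is complete, algebraically closed and of residue characteristic zero. We write the valuation additively as $\nu\colon k^\times\to\bR$. Its image $\Gamma$ is divisible and dense. Fix $\pi\in k^\times$ with $\nu(\pi)>0$.

The generic and special fibers of a $\kc$-scheme $Z$ are $Z_\eta$ and $Z_s$. We call $Z$ \emph{admissible} if it is flat and of finite type. It is then finitely presented \cite[I, 3.4.7]{RG}. It is \emph{$\eta$-smooth} if $Z_\eta$ is smooth. A \emph{modification} is a proper morphism of admissible schemes that is an isomorphism on generic fibers.

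\subsection{Toroidal schemes}

\subsubsection{Polyhedra}\label{toricsec}
A \emph{monomial} in $t_1,\dots,t_r$ is an element $\mu=at^m$ with $a\in k^\times$ and $m\in\bZ^r$. It defines the affine function $\mu(u)=\nu(a)+\langle m,u\rangle$ on $\bR^r$. A \emph{polyhedron} is a non-empty set $\Pi\subset\bR^r$ that contains no line and is given by finitely many inequalities $\mu(u)\ge0$. A \emph{polytope} is a bounded polyhedron. Let $\kc[\Pi]$ be the span of the monomials that are non-negative on $\Pi$, and put $W_\Pi=\Spec\kc[\Pi]$. We use the following standard facts, see \cite[\S\S6--7]{Gub}.

\begin{itemize}
\item[(T1)] The scheme $W_\Pi$ is admissible and normal, and its special fiber is reduced. If $\Pi$ is given by the inequalities $\mu_i\ge0$, then $\kc[\Pi]$ is the integral closure of $\kc[\mu_1,\dots,\mu_e]$ in $k[t^{\pm1}]$, and it is finite over this ring.
\item[(T2)] Torus orbits in $(W_\Pi)_s$ correspond to faces $F$ of $\Pi$. The scheme $W_F$ is open in $W_\Pi$, and the orbit of $F$ lies in the closure of every orbit of $(W_F)_\eta$. The generic fiber $(W_F)_\eta$ is the torus if and only if $F$ is bounded. Also, $W_F$ is the product of a torus and a scheme $W_{F'}$ with $F'$ full-dimensional.
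\item[(T3)] The normalized blow-up of an ideal generated by monomials $\mu_1,\dots,\mu_e$ is glued from the schemes $W_\sigma$, where $\sigma$ runs over the domains of linearity of $\min_i\mu_i$ on $\Pi$.
\end{itemize}

\subsubsection{Charts}
An admissible $\eta$-smooth scheme is \emph{toroidal} if every point of its special fiber has an \'etale neighborhood that is smooth over $W_\Delta$ for some polytope $\Delta$. Its special fiber is then reduced.

A \emph{centered chart} at a closed point $y\in V_s$ is an \'etale morphism
$$(t,x)\colon V\to W_\Delta\times\bA^n$$
such that the polytope $\Delta\subset\bR^r$ is full-dimensional, $y$ maps to the closed orbit of $(W_\Delta)_s$, which is a point, and $x_j(y)=0$ for all $j$. By (T2), a toroidal scheme has centered charts \'etale-locally at all closed points of its special fiber.

Given a centered chart, let $\mathfrak m$ be the maximal ideal of $\cO_{V_s,y}$. Let $\mathfrak n\subset\mathfrak m$ be the ideal generated by the monomials $at^m\in\kc[\Delta]$ with $m\ne0$. The $x_j$ form a basis of $\mathfrak m/(\mathfrak m^2+\mathfrak n)$.

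\begin{lem}\label{chartlem}
Let $(t,x)$ be a centered chart at $y$. Let $t'_i=c_it_i$ with $c_i\in\cO_{V,y}^\times$, and let $x'_1,\dots,x'_n\in\cO_{V,y}$ lift a basis of $\mathfrak m/(\mathfrak m^2+\mathfrak n)$. Then $(t',x')$ is a centered chart on a neighborhood of $y$.
\end{lem}
\begin{proof}
Each monomial changes by a unit, so $(t',x')$ defines a morphism to $W_\Delta\times\bA^n$ near $y$. The new monomials and the $x'_j$ generate $\mathfrak m$. Hence the induced map of completed local rings of the special fibers is onto. The old chart identifies these two noetherian rings, so the map is an isomorphism. Thus the morphism of special fibers is \'etale at $y$. Both schemes are flat and finitely presented over $\kc$, and the fiber criterion finishes the proof.
\end{proof}

\subsection{Relative desingularization}

\subsubsection{Families}
Let $B$ be an affine integral log smooth variety over $\bQ$. A \emph{family} over $B$ is a flat affine $B$-scheme $Z$ of finite type whose generic fiber is smooth and equidimensional. We give $Z$ the log structure pulled back from $B$. We need the following special case of the relative desingularization theorem.

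\begin{theor}[{\cite[\S1.2]{ATW}}]\label{atw}
There is a class of families, which we call resolvable, and for each resolvable $Z/B$ a proper birational morphism $R(Z/B)\to Z$ from a fine saturated logarithmic Deligne--Mumford stack, with the following properties.

(i) The stack $R(Z/B)$ is log smooth over $B$, and its coarse space is projective over $Z$. Its stabilizers are diagonalizable and act trivially on the stalks of the characteristic monoid.

(ii) We have $R(B/B)=B$. If $Z/B$ is resolvable and $Z_1\to Z$ is a smooth morphism of families, then $Z_1/B$ is resolvable and $R(Z_1/B)=R(Z/B)\times_ZZ_1$.

(iii) Resolvability is preserved by dominant logarithmic morphisms $B_1\to B$, and $R$ commutes with the corresponding saturated base changes.

(iv) For each family there is a projective birational morphism $B'\to B$, with $B'$ log smooth, such that the family becomes resolvable over the affine opens of $B'$.
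\end{theor}

The assertions on the coarse space and the stabilizers reflect the construction: $R(Z/B)$ is the strict transform of $Z$ under a sequence of Kummer blow-ups of an ambient affine space. By (ii), over the locus where $Z\to B$ is smooth, $R(Z/B)\to Z$ is an isomorphism of log schemes.

\subsubsection{Passage to $\kc$}\label{stacksec}
Call $B$ as above a \emph{base} if $\cO(B)$ is given as a subring of $\kc$. By Hironaka's theorem and the valuative criterion of properness, the bases form a filtered system with $\bigcup_B\cO(B)=\kc$. By the same criterion, if $B'\to B$ is as in Theorem~\ref{atw}(iv), then some affine open of $B'$ is a base.

Let $Z$ be an affine admissible $\eta$-smooth scheme with $Z_\eta$ equidimensional. By \cite[\S\S8, 11.2, 17.7]{EGA} it descends to a family $Z_B$ over a base $B$, and by Theorem~\ref{atw}(iv) we may take this family resolvable. The generic fiber of $R(Z_B/B)\times_B\Spec\kc$ is $Z_\eta$, with trivial log structure. Define

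\begin{itemize}
\item $\cZ$ to be the normalization of $R(Z_B/B)\times_B\Spec\kc$ in $Z_\eta$, and
\item $\cE$ to be the pullback to $\cZ$ of the logarithmic tangent bundle of $R(Z_B/B)$ over $B$.
\end{it emize}

By Theorem~\ref{atw}(iii), the pair $(\cZ,\cE)$ is independent of $B$ and $Z_B$.

\begin{lem}\label{locallem}
Let $y$ be a closed point of $\cZ_s$ with stabilizer $G$. \'Etale-locally on the coarse space, $\cZ=[V/G]$, where $V$ is affine and $G$ fixes the point $y\in V$. One can choose $V$ so that it has a centered chart $(t,x)$ at $y$ with the following properties.

(a) The functions $t_i$ and $x_j$ are eigenfunctions of $G$.

(b) The bundle $\cE$ has the basis dual to $dt_i/t_i,\ dx_j$.

(c) The characters of the $t_i$ generate the character group of $G$.
\end{lem}
\begin{proof}
Step 1. \emph{There is a centered chart that satisfies (b).} By Kato's criterion \cite[Theorem 3.5]{Kato}, \'etale-locally $R(Z_B/B)\to B$ has a chart $Q\to P$ with $Q^{\rm gp}\subset P^{\rm gp}$. The pullback to $\kc$ is then smooth over
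$$W_0=\Spec\bigl(\kc\otimes_{\bZ[Q]}\bZ[P]\bigr).$$
Let $W_1\subset(W_0)_\eta$ be the locus where $P$ is invertible. It is a torsor under a diagonalizable group, hence a finite disjoint union of tori. Its preimage in our chart is the whole generic fiber, since the log structure is trivial there.

By (T1), the components of the normalization of $W_0$ in $W_1$ that meet the special fiber have the form $W_\Pi$. Normalization commutes with smooth base change. So \'etale-locally at $y$ the stack $\cZ$ is smooth over some $W_F$, with $y$ mapping to the orbit of $F$. In particular, the normalization defining $\cZ$ is finite.

If $F$ were unbounded, then by (T2) and openness of smooth morphisms the generic fiber would not map into the torus. Thus $F$ is a polytope, and (T2) gives a centered chart. Each $t_i$ is a constant multiple of an element of $P^{\rm gp}$, and (b) holds.

Step 2. \emph{We can achieve (a).} The presentation $\cZ=[V/G]$ is the usual local description of a Deligne--Mumford stack over its coarse space. We work in the strict henselization of $V$ at $y$ and then spread out.

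The group $G$ is abelian and acts trivially on the characteristic monoid. Hence $g(t_i)/t_i$ is a unit for $g\in G$, and its value at $y$ is a character $\psi_i(g)$. The projection
$$t'_i=|G|^{-1}\sum_{g\in G}\psi_i(g)^{-1}g(t_i)$$
is an eigenfunction, and $t'_i/t_i$ is a unit with value $1$ at $y$. The ideal $\mathfrak n$ is $G$-stable, so we can lift a basis of $\mathfrak m/(\mathfrak m^2+\mathfrak n)$ to eigenfunctions $x'_j$. By Lemma~\ref{chartlem}, $(t',x')$ is a centered chart.

In the fiber of $\cE^\vee$ at $y$, the differentials of all regular functions span the same space as the $dx_j$, or as the $dx'_j$. Modulo this space $dt'_i/t'_i=dt_i/t_i$. So (b) persists.

Step 3. \emph{Property (c).} The chart $V\to W=W_\Delta\times\bA^n$ is now $G$-equivariant and \'etale, and $y$ is a fixed point. After shrinking $V$, the morphism $V/G\to W/G$ is therefore \'etale and
\begin{equation}\label{luna}
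V=V/G\times_{W/G}W.
\end{equation}
Let $H\subset G$ be the common kernel of the $\psi_i$. By \eqref{luna}, $H$ acts trivially on the subscheme $\{x=0\}$ of $V$. This subscheme contains $y$ and is \'etale over $W_\Delta$, so its generic fiber is non-empty. But $G$ acts freely on $V_\eta$, because $\cZ_\eta$ is a scheme. Hence $H=1$.
\end{proof}

\subsection{Removal of the stabilizers}
Let $q\colon\cZ\to\cZ_\cs$ be the coarse space, and let $\cJ$ be the zeroth Fitting ideal of
$$\Coker(q^*q_*\cE\to\cE).$$
This ideal is trivial on the generic fiber. We define $T(Z)$ to be the coarse space of the normalized blow-up of $\cZ$ along $\cJ$.

\begin{prop}\label{torifprop}
The morphism $T(Z)\to Z$ is a projective modification, and $T(Z)$ is toroidal.
\end{prop}
\begin{proof}
Step 1. \emph{Reduction to a toric computation.} Take $y$, $G$, $V$ and $(t,x)$ as in Lemma~\ref{locallem}. Let $\chi_j$ be the character of $x_j$, and let $I_j\subset\cO(V)$ be the ideal generated by all eigenfunctions of character $\chi_j$. The fields $t_i\partial/\partial t_i$ are invariant, and $f\,\partial/\partial x_j$ is invariant exactly when $f$ has character $\chi_j$. So the cokernel above is $\bigoplus_j\cO_V/I_j$, and $\cJ=I_1\cdots I_n$.

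By \eqref{luna}, each $I_j$ is pulled back from the analogous ideal on $W$. Since $V/G\to W/G$ is \'etale, it suffices to treat the case
$$V=W=W_\Pi,\qquad \Pi=\Delta\times\bR_{\ge0}^n.$$
We regard monomials in $t$ and $x$ as affine functions on $\Pi$. Let $M_j$ be the set of monomials in $\kc[\Pi]$ of character $\chi_j$. Then $I_j$ is generated by $M_j$. Finitely many elements suffice, because $\kc[\Pi]$ is finite over its invariants and each eigenspace is a direct summand.

By (T3), the normalized blow-up is covered by the $G$-stable schemes $W_\sigma$, where $\sigma$ is a full-dimensional polyhedron of the form
\begin{equation}\label{cell}
\sigma=\{u\in\Pi:\ g_i(u)\le\mu(u)\text{ for all }i\text{ and all }\mu\in M_i\},\qquad g_i\in M_i.
\end{equation}

Step 2. \emph{The polyhedron $\sigma$ splits.} Let $U$ be the set of indices $j$ such that $x_j(u)$ is unbounded on $\sigma$. By Lemma~\ref{locallem}(c), each $M_i$ contains a monomial in $t$ alone. Therefore $g_i(u)$ is bounded on $\sigma$. The $x_j$ occur in $g_i$ with non-negative exponents, so $g_i$ involves no $x_j$ with $j\in U$.

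For $j\in U$ replace the variable $x_j$ by $z_j=x_j/g_j$. This is an invertible monomial change of coordinates, and $z_j$ is $G$-invariant. Let $\sigma'$ be the polyhedron, in the remaining coordinates, defined by those inequalities of \eqref{cell} and of $\Pi$ that involve no $x_j$ with $j\in U$. We claim that
$$\sigma=\sigma'\times\{z_j(u)\ge0:\ j\in U\}.$$

The inclusion of $\sigma$ in the right-hand side is clear, since $x_j\in M_j$. Conversely, let $u$ lie in the right-hand side. For $j\in U$ we have $x_j(u)\ge g_j(u)\ge0$, so $u\in\Pi$. Given $\mu\in M_i$, let $\mu'$ be obtained from $\mu$ by substituting $g_j$ for $x_j$ for all $j\in U$. Then $\mu'\in M_i$, and $\mu'$ involves no $x_j$ with $j\in U$. Hence $g_i(u)\le\mu'(u)\le\mu(u)$, which proves the claim. By the definition of $U$, the polyhedron $\sigma'$ is bounded.

Step 3. \emph{End of proof.} We have shown that $W_\sigma=W_{\sigma'}\times\bA^U$, where $G$ acts trivially on the second factor and through the torus on the first. The ring $\kc[\sigma']^G$ is spanned by the monomials whose exponents lie in a sublattice of finite index. In a basis of this sublattice it is again the ring of a polytope. So $W_\sigma/G$ is toroidal, and hence so is $T(Z)$.

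Finally, $\cZ_\cs$ is finite over $R(Z_B/B)_\cs\times_B\Spec\kc$, so it is projective over $Z$. The coarse space of the blow-up of $\cJ$ is the Proj of the finitely generated algebra $\bigoplus_eq_*(\cJ^e)$. By Step 1 and (T1), $T(Z)$ is finite over it. All these morphisms are isomorphisms on generic fibers.
\end{proof}

\subsection{The canonical toroidal modification}

\begin{theor}\label{algth}
Every affine admissible $\eta$-smooth scheme $Z$ with equidimensional generic fiber has a projective modification $T(Z)\to Z$ with $T(Z)$ toroidal, such that:

(i) $T(\Spec\kc)=\Spec\kc$, and $T(Z_1)=T(Z)\times_ZZ_1$ for each smooth morphism $Z_1\to Z$ of such schemes;

(ii) $T$ commutes with base change along isometric embeddings of complete algebraically closed fields.
\end{theor}
\begin{proof}
It remains to check the two compatibilities. In (i), choose a base over which $Z_1\to Z$ descends to a smooth morphism of resolvable families. Theorem~\ref{atw}(ii) gives $\cZ_1=\cZ\times_ZZ_1$. The bundle $\cE_1$ is an extension of the pullback of $\cE$ by the pullback of the tangent bundle of $Z_1/Z$. The latter comes from the coarse space. The functor $q_*$ is exact and commutes with flat base change. So the cokernel that defines $\cJ_1$ is the pullback of the one that defines $\cJ$. Normalized blow-ups and coarse spaces commute with smooth base change, and (i) follows.

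In (ii), a base for the smaller field is also a base for the larger one. The rings $\kc[\Pi]$ commute with the base change, hence so do the local descriptions in Lemma~\ref{locallem} and Proposition~\ref{torifprop}.
\end{proof}

\section{The formal and analytic cases}\label{formalsec}

\subsection{Formal models}
Admissible formal $\kc$-schemes are assumed quasi-compact. We view the generic fiber $\gX_\eta$ as a compact strictly $k$-analytic space, and call $\gX$ \emph{rig-smooth} if $\gX_\eta$ is quasi-smooth. Modifications and toroidal formal schemes are defined as for schemes, using the $\pi$-adic completions $\widehat W_\Delta$.

\subsubsection{Reduced models}\label{redsec}
Suppose that $\gX_s$ is reduced. Then each affine open $\gU\subset\gX$ equals $\Spf\cO(\gU_\eta)^\circ$, see \cite[Proposition 1.1]{BLR}. The intersection of two affine opens is recovered from the intersection of their generic fibers by the reduction map. So such a model is determined by the generic fibers of the members of one affine covering.

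\begin{lem}\label{pertlem}
Let $\gY$ be an affine admissible formal scheme, and let $\gY'\to\gY$ be a modification with reduced special fiber. There is an integer $N$ with the following property. If $\phi,\psi\colon\gX\to\gY$ are smooth morphisms from an affine formal scheme and $\phi\equiv\psi$ modulo $\pi^N$, then the modifications $\phi^*\gY'$ and $\psi^*\gY'$ of $\gX$ coincide.
\end{lem}
\begin{proof}
Cover $\gY'$ by finitely many affine opens, with generic fibers $V_j\subset\gY_\eta$. By the Gerritzen--Grauert theorem, each $V_j$ is a finite union of rational domains
$$\{|f_1|,\dots,|f_e|\le|f_0|\},\qquad f_i\in\cO(\gY).$$
Choose $N$ so that $\max_i|f_i|>|\pi|^N$ on $\gY_\eta$ for each of these domains. We have $|\phi^*f_i-\psi^*f_i|\le|\pi|^N$, so each domain has the same preimage under $\phi_\eta$ and $\psi_\eta$. Hence $\phi_\eta^{-1}(V_j)=\psi_\eta^{-1}(V_j)$ for all $j$. Both pullbacks have reduced special fiber, and they agree by \S\ref{redsec}.
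\end{proof}

\subsection{Approximation}
Let $\gX$ be affine and rig-smooth, with equidimensional generic fiber. By Elkik's theorem \cite[Th\'eor\`eme 7]{Elk}, in the form given in \cite[\S3.1]{Tem17}, we have $\gX=\widehat Z$ for an affine admissible $\eta$-smooth $Z$. Components of $Z_\eta$ of a different dimension are closed in $Z$ and can be discarded. We call the resulting $Z$ an \emph{algebraization} of $\gX$.

\begin{lem}\label{approxlem}
Let $Z_1$ and $Z_2$ be algebraizations of $\gX_1$ and $\gX_2$, and let $\phi\colon\gX_1\to\gX_2$ be a smooth morphism. Then $\widehat{T(Z_1)}=\phi^*\widehat{T(Z_2)}$ as modifications of $\gX_1$.
\end{lem}
\begin{proof}
Write $Z_i=\Spec A_i$, and let $A$ be the henselization of $A_1$ along $\pi$. Choose $N\ge1$ as in Lemma~\ref{pertlem} for the modification $\widehat{T(Z_2)}$.

Since $(Z_2)_\eta$ is smooth, its $A[1/\pi]$-points are dense in its $\widehat A[1/\pi]$-points \cite[Proposition 5.4.21]{GR}. Also $A[1/\pi]\cap\widehat A=A$. So there is a homomorphism $A_2\to A$ congruent to $\phi^*$ modulo $\pi^N$. It factors through an \'etale $A_1$-algebra $A_3$ with $A_3/\pi A_3=A_1/\pi A_1$.

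Put $Z_3=\Spec A_3$. Then $\widehat Z_3=\gX_1$, and we have a morphism $\psi\colon Z_3\to Z_2$ with $\widehat\psi\equiv\phi$ modulo $\pi^N$. By the fiber criterion, $\psi$ is smooth along the special fiber. After inverting an element of $1+\pi A_3$ it is smooth. Theorem~\ref{algth}(i), applied to $Z_3\to Z_1$ and to $\psi$, and Lemma~\ref{pertlem} now give
\[
\widehat{T(Z_1)}=\widehat{T(Z_3)}=\widehat\psi^{\,*}\widehat{T(Z_2)}=\phi^*\widehat{T(Z_2)}.\qedhere
\]
\end{proof}

\subsection{Canonical toroidal models}

\begin{theor}\label{formalth}
Let $k$ be complete, algebraically closed and of residue characteristic zero. Every rig-smooth admissible formal $\kc$-scheme $\gX$ has a modification $T(\gX)\to\gX$ with $T(\gX)$ toroidal, such that:

(i) $T(\gX_1)=T(\gX)\times_\gX\gX_1$ for every smooth morphism $\gX_1\to\gX$;

(ii) $T(\gX)\to\gX$ is an isomorphism over the smooth locus of $\gX$;

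(iii) $T$ commutes with base change along isometric embeddings of complete algebraically closed fields.

In particular, every automorphism of $\gX$ that covers an isometry of $k$ lifts to $T(\gX)$.
\end{theor}
\begin{proof}
Suppose first that $\gX_\eta$ is equidimensional. For an affine open $\gU\subset\gX$ choose an algebraization $Z$ and put $T(\gU)=\widehat{T(Z)}$. Lemma~\ref{approxlem}, applied to the identity of $\gU$, shows that this is independent of $Z$. Applied to open immersions, it shows that these modifications agree on overlaps. An isomorphism between two modifications is unique, so they glue to a toroidal modification $T(\gX)$.

In general, let $\gX^{(d)}$ be the closure of the union of the $d$-dimensional components of $\gX_\eta$, and put $T(\gX)=\coprod_dT(\gX^{(d)})$. These closures commute with smooth base change, up to a shift of $d$. So (i) follows from Lemma~\ref{approxlem}. Applying (i) to the smooth locus, mapped to $\gX$ and to $\Spf\kc$, gives (ii). Part (iii) follows from Theorem~\ref{algth}(ii).
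\end{proof}

\subsection{Polystable reduction and local uniformization}
A \emph{model semistable} formal scheme is one of the form
$$\Spf\bigl(\kc\{t_0,\dots,t_n\}/(t_0\cdots t_m-a)\bigr),\qquad 0\ne a\in\kc,\quad 0\le m\le n.$$
A formal scheme is \emph{strictly semistable} if it locally has an \'etale morphism to a model semistable one. It is \emph{strictly polystable} if it locally has an \'etale morphism to a finite product of them. These definitions make sense over any complete ground field.

\subsubsection{The subdivision theorem}
Give a toroidal formal scheme the log structure of functions invertible on the generic fiber. This log structure is generated by the monomials of any chart, so it is vertical and log smooth over $\kc$. We use the main result of \cite{ALPT} in the following form.

\begin{theor}[{\cite[\S5]{ALPT}}]\label{alpt}
Every toroidal formal $\kc$-scheme has a log blow-up that is strictly polystable.
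\end{theor}

This is a theorem about the sheaf of monoids, so no algebraicity is involved: the subdivision can be chosen on the reduction modulo $\pi$. Strictness comes from a preliminary log blow-up that makes the log structure Zariski, as in \cite[\S5]{Niz}. The charts then exist Zariski-locally by the argument of Lemma~\ref{chartlem}.

\subsubsection{Covering by simplices}
Call a simplex \emph{standard} if it is the image of
$$\{u:\ u_i\ge0,\ u_1+\dots+u_r\le\gamma\},\qquad 0<\gamma\in\Gamma,$$
under an element of $\mathrm{GL}_r(\bZ)\ltimes\Gamma^r$. For such a simplex $S$ we have $\kc[S]\simeq\kc[t_0,\dots,t_r]/(t_0\cdots t_r-a)$ with $\nu(a)=\gamma$. The next lemma generalizes an example in \cite[\S1.1]{Tem17}.

\begin{lem}\label{simplexlem}
Every full-dimensional polytope $\Delta\subset\bR^r$ is a finite union of standard simplices, which may overlap.
\end{lem}
\begin{proof}
By compactness, it suffices to cover a neighborhood in $\Delta$ of each point $u$ by finitely many standard simplices contained in $\Delta$. Let $F$ be the face whose relative interior contains $u$. Near $u$, the polytope coincides with $u+C$ for a rational cone $C$. Write $C$ as a finite union of cones $C_i$, each spanned by a basis of $\bZ^r$. Let $S_i$ be the convex hull of $0$ and this basis. For some $c>0$, the union of the $S_i$ contains all vectors of $C$ of length less than $c$.

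Take a small $\gamma\in\Gamma_{>0}$. The points with coordinates in $\Gamma$ are dense in $F$, so we can choose such a point $u'\in F$ with $|u-u'|<c\gamma$. We have $u'+C=u+C$. So for small $\gamma$ the standard simplices $u'+\gamma S_i$ lie in $\Delta$ and cover a neighborhood of $u$.
\end{proof}

\begin{theor}\label{closedth}
Theorem~\ref{main} holds, with $l=k$, when $k$ is algebraically closed.
\end{theor}
\begin{proof}
Since $X$ is quasi-smooth, $\gX$ is rig-smooth. Theorem~\ref{alpt} applied to $T(\gX)$ gives (i).

For (ii), cover the resulting model by affine opens $\gU$ with \'etale morphisms $\gU\to\widehat W_\Delta\times\widehat\bA^n$, where $\Delta$ is a product of standard simplices. Write $\Delta=\bigcup S_i$ as in Lemma~\ref{simplexlem}. The formal scheme $\gU\times_{\widehat W_\Delta}\widehat W_{S_i}$ is affine and strictly semistable. Its generic fiber is the affinoid domain of $\gU_\eta$ where $(\nu(t_1),\dots,\nu(t_r))\in S_i$. These domains cover $X$, and by \S\ref{redsec} their models are given by the rings of power-bounded functions.
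\end{proof}

\subsection{Descent to a finite extension}\label{descsec}
Now let $k$ be as in Theorem~\ref{main}, and let $K$ be its completed algebraic closure. We write $l$ for a finite extension of $k$ in $K$, and use subscripts for ground field extensions.

\begin{lem}\label{desclem}
Let $U\subset X_K$ be a strictly affinoid domain such that $\Spf\cO(U)^\circ$ is \'etale over a product of $e$ model semistable formal schemes. For all large $l$ there is an affinoid domain $U'\subset X_l$ such that
$$U=U'_K,\qquad \cO(U)^\circ=\cO(U')^\circ\widehat\otimes_{l^\circ}K^\circ,$$
and $\Spf\cO(U')^\circ$ is \'etale over a product of $e$ model semistable formal $l^\circ$-schemes.
\end{lem}
\begin{proof}
The domain $U$ is a finite union of rational domains in affinoids defined over $k$. A rational domain does not change when its defining functions are slightly perturbed. So $U=U'_K$ for a compact domain $U'\subset X_l$, and $\cO(U)=\cO(U')\widehat\otimes_lK$. In particular, the functions defined over finite extensions are dense in $\cO(U)$.

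Perturbing a system of affinoid generators, we may assume that a closed immersion of $U$ into a polydisc is defined over $l$. Closed immersions descend, so $U'$ is affinoid. By the reduced fiber theorem \cite{BLR}, after enlarging $l$ the ring $\cO(U')^\circ$ is topologically of finite type and has geometrically reduced special fiber. It then commutes with the base change to $K$.

Consider one factor $t_0\cdots t_m=a$ of the chart. Multiplying $t_0$ by a unit of $K^\circ$, we can assume that $a\in l$. Replace $t_1,\dots,t_n$ by very close functions $t'_1,\dots,t'_n$ defined over $l$, and put $t'_0=a/(t'_1\cdots t'_m)$. The functions $t_1,\dots,t_m$ are invertible on $U$, so $t'_0$ is close to $t_0$. Do this for every factor. The new morphism agrees with the old one on special fibers, hence it is \'etale over $K^\circ$. By faithful flatness it is \'etale over $l^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
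Apply Theorem~\ref{closedth} to $X_K$. Part (ii) follows at once from Lemma~\ref{desclem} with $e=1$.

For (i), cover the strictly polystable model of $X_K$ by finitely many affine opens $\gU_j$. Choose them so that each has a polystable chart and maps into an affine open of $\gX$. Let $U'_j\subset X_l$ be the affinoid domains given by Lemma~\ref{desclem}, and put $\gU'_j=\Spf\cO(U'_j)^\circ$.

The open subset $\gU_i\cap\gU_j$ of $\gU_j$ is Galois-invariant, since its generic fiber is defined over $l$. So it descends to an open formal subscheme of $\gU'_j$ with generic fiber $U'_i\cap U'_j$. As in \S\ref{redsec}, the $\gU'_j$ glue along these opens to a strictly polystable model of $X_l$. Functions on an affine open of $\gX$ are power-bounded on each $U'_j$ that maps into it, so this model dominates $\gX\otimes_{\kc}l^\circ$.
\end{proof}

\begin{thebibliography}{AKMW}

\bibitem[AdJ]{AdJ} D. Abramovich and A. J. de Jong, \emph{Smoothness, semistability, and toroidal geometry}, J. Algebraic Geom. \textbf{6} (1997), 789--801.

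\bibitem[AK]{AK} D. Abramovich and K. Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. \textbf{139} (2000), 241--273.

\bibitem[AKMW]{AKMW} D. Abramovich, K. Karu, K. Matsuki and J. W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. \textbf{15} (2002), 531--572.

\bibitem[AT]{AT} D. Abramovich and M. Temkin, \emph{Torification of diagonalizable group actions on toroidal schemes}, J. Algebra \textbf{472} (2017), 279--338.

\bibitem[ATW]{ATW} D. Abramovich, M. Temkin and J. W{\l}odarczyk, \emph{Relative desingularization and principalization of ideals}, arXiv:2003.03659.

\bibitem[ALPT]{ALPT} K. Adiprasito, G. Liu, I. Pak and M. Temkin, \emph{Log smoothness and polystability over valuation rings}, arXiv:1806.09168.

\bibitem[Ber]{Ber} V. Berkovich, \emph{Smooth $p$-adic analytic spaces are locally contractible}, Invent. Math. \textbf{137} (1999), 1--84.

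\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{Formal and rigid geometry IV. The reduced fibre theorem}, Invent. Math. \textbf{119} (1995), 361--398.

\bibitem[EGA]{EGA} A. Grothendieck and J. Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV}, Publ. Math. IH\'ES, 1964--1967.

\bibitem[Elk]{Elk} R. Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. \textbf{6} (1973), 553--603.

\bibitem[GR]{GR} O. Gabber and L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem[Gub]{Gub} W. Gubler, \emph{A guide to tropicalizations}, Contemp. Math. \textbf{589} (2013), 125--189.

\bibitem[Har]{Hartl} U. Hartl, \emph{Semi-stable models for rigid-analytic spaces}, Manuscripta Math. \textbf{110} (2003), 365--380.

\bibitem[Kat]{Kato} K. Kato, \emph{Logarithmic structures of Fontaine--Illusie}, in: Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989, 191--224.

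\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[Niz]{Niz} W. Nizio{\l}, \emph{Toric singularities: log-blow-ups and global resolutions}, J. Algebraic Geom. \textbf{15} (2006), 1--29.

\bibitem[PS]{PS} A. Perry and S. Schreieder, \emph{Resolution of singularities in large characteristic}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem[RG]{RG} M. Raynaud and L. Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971), 1--89.

\bibitem[Tem08]{Tem08} M. Temkin, \emph{Desingularization of quasi-excellent schemes in characteristic zero}, Adv. Math. \textbf{219} (2008), 488--522.

\bibitem[Tem12]{Tem12} M. Temkin, \emph{Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case}, Duke Math. J. \textbf{161} (2012), 2207--2254.

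\bibitem[Tem17]{Tem17} M. Temkin, \emph{Altered local uniformization of Berkovich spaces}, Israel J. Math. \textbf{221} (2017), 585--603.

\end{thebibliography}

\end{document}
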